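\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem*{theoA}{Theorem~A}
\newtheorem*{theoB}{Theorem~B}
\newtheorem*{corA}{Corollary~A}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\LCD}{LCD}
\DeclareMathOperator{\dist}{dist}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Net{{\mathcal N}}
\def\Event{{\mathcal E}}
\def\eps{\varepsilon}
\def\ii{{\bf i}}
\def\one{{\bf 1}}
\def\HS{{\rm HS}}

\begin{document}

\title{Delocalization of random kernels, and sharp invertibility of matrices with i.i.d.\ heavy-tailed entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the smallest singular value $s_n(A)$ of an $n\times n$ matrix whose entries are
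independent copies of a real random variable with mean zero and variance one.
With no other assumption on the entries, we show that
$$\P\{s_n(A)\le\eps n^{-1/2}\}=(1+o(1))\bigl(1-e^{-\eps-\eps^2/2}\bigr)+O(e^{-cn})$$
uniformly in $\eps\ge0$. Thus the unspecified constant in the small ball estimate of Rebrova and Tikhomirov
can be replaced with the optimal $1+o(1)$. The result extends the universality theorem of Tao and Vu,
which requires a high moment, and the theorem of Sah, Sahasrabudhe and Sawhney, which requires subgaussian entries.
The relative error is polynomially small as soon as some moment of order greater than two is finite.
Along the way, we obtain optimal delocalization of the normal to a random hyperplane
under the second moment assumption.
\end{abstract}

\section{Introduction}

The object of this paper is an $n\times n$ real random matrix $A=(a_{ij})$ about which we assume only that
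\begin{equation}\tag{*}\label{model}
\mbox{the $a_{ij}$ are independent copies of a variable $\xi$ with $\E\xi=0$ and $\E\xi^2=1$.}
\end{equation}
Since $\xi$ is not constant, there are $\widetilde v\in(0,1]$ and $\widetilde u\in(0,1)$ for which
\begin{equation}\label{levy}
\sup_{\lambda\in\R}\P\{|\xi-\lambda|\le\widetilde v\}\le\widetilde u .
\end{equation}
Rebrova and Tikhomirov \cite[Theorem~B]{RT} proved that the smallest singular value of $A$ satisfies
\begin{equation}\label{RT bound}
\P\{s_n(A)\le\eps n^{-1/2}\}\le L\eps+u^n,\qquad\eps>0,\quad n\ge n_0,
\end{equation}
where $L>0$, $u\in(0,1)$ and $n_0$ are determined by $\widetilde v$ and $\widetilde u$. Our question is:
{\it what is the actual size of the probability in \eqref{RT bound}, and does it depend on the law of $\xi$?}

For Gaussian entries, Edelman \cite{Edelman} showed that this probability converges to
$$F(\eps):=1-\exp(-\eps-\eps^2/2).$$
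We prove that $F$ gives the answer for every law, with a vanishing {\it relative} error, down to exponentially
small $\eps$. The error is controlled by
$$\beta_n:=\E\,\xi^2\min\bigl(1,|\xi|/\sqrt n\bigr).$$

\begin{theoA}
There is a universal constant $\gamma>0$ (one can take $\gamma=1/3150$) with the following property.
Let $A$ satisfy \eqref{model} and \eqref{levy}. Then for all $n\ge1$ and $\eps\ge0$,
$$\bigl|\P\{s_n(A)\le\eps n^{-1/2}\}-F(\eps)\bigr|\le C\beta_n^{\,\gamma}\,F(\eps)+Ce^{-cn},$$
where $C,c>0$ depend only on $\widetilde v$ and $\widetilde u$.
\end{theoA}

By dominated convergence, $\beta_n\to0$ for every fixed law. Also,
$\beta_n\le n^{-\eta/2}\,\E|\xi|^{2+\eta}$ for $\eta\in(0,1]$, and $F(\eps)\le\eps$. This gives

\begin{corA}
Fix any law with mean zero and variance one. Then the distribution function of $\sqrt n\,s_n(A)$ converges to $F$.
Moreover, there are $u\in(0,1)$ and a sequence $\delta_n\to0$ such that for all large $n$,
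$$\P\{s_n(A)\le\eps n^{-1/2}\}\le(1+\delta_n)\,\eps+u^n,\qquad\eps\ge0 .$$
If $\E|\xi|^{2+\eta}<\infty$ for some $\eta\in(0,1]$, one can take $\delta_n=O(n^{-\gamma\eta/2})$.
\end{corA}

As $F'(0)=1$, there is no law for which $1+\delta_n$ can be replaced with a constant less than one.
Some dependence of the error on the tail of $\xi$ is unavoidable; see Remark~\ref{necessity}.

Our second result explains why heavy tails do not affect the limit.

\begin{theoB}
Let $n\ge2$, and let $B$ be formed by $n-1$ rows of a matrix satisfying \eqref{model} and \eqref{levy}. Then for every $t>0$,
$$\P\bigl\{\|x\|_\infty>t\,n^{-1/2}\mbox{ for some unit vector }x\in\ker B\bigr\}\le Cn\exp(-ct^2),$$
where $C,c>0$ depend only on $\widetilde v$ and $\widetilde u$.
\end{theoB}

Thus the largest coordinate of the random normal is $O(\sqrt{\ln n/n})$, as for a uniform point on the sphere.
For subgaussian entries, a bound of this order is due to Nguyen and Vu \cite{NV}.

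\bigskip

We now compare Theorem~A with earlier work.

Inequality \eqref{RT bound} was first proved by Rudelson and Vershynin \cite{RV} for subgaussian entries.
After \cite{RT}, Livshyts \cite{Livshyts} and Livshyts, Tikhomirov and Vershynin \cite{LTV}
relaxed the assumptions of equal distribution and zero mean.
Upper bounds of the correct order under the second moment assumption were found by Tatarko \cite{Tatarko}
for $s_n(A)$, and by Fernandez and Polavarapu \cite{FP} for intermediate singular values.
All of these results involve unspecified constant factors.

Exact asymptotics have required more of the entries. Tao and Vu \cite{TV smin} established convergence to $F$,
with an additive error $n^{-c}$, when $\xi$ has a sufficiently high moment.
Universality is also known for sparse \cite{CL} and L\'evy \cite{Louvaris} ensembles, under hypotheses which
a general law in \eqref{model} does not satisfy.
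The result closest to ours is that of Sah, Sahasrabudhe and Sawhney \cite{SSS}. For subgaussian $\xi$, they
matched the probability in \eqref{RT bound} with its Gaussian counterpart up to a relative error
$O((\ln n)^{-1/16})$ and an exponentially small additive term. H\"aggblom \cite{Haggblom} obtained a version for products
with a fixed matrix, again for subgaussian entries.
Theorem~A removes the subgaussian assumption of \cite{SSS}, and in the subgaussian case it improves the rate from logarithmic to polynomial.
To our knowledge, even convergence in distribution was not known under \eqref{model} alone.

For random signs, Spielman and Teng \cite{ST} conjectured \eqref{RT bound} with $L=1$.
This was recently proved by He and Cheng \cite{HC}, and with the optimal $u=1/2+o(1)$ by Gong \cite{Gong}.
For that particular law, their upper bounds are stronger than Corollary~A.
We make no attempt to optimize $\gamma$ or $c$.

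\bigskip

The proof has three parts. The first is an inequality which bounds one coordinate of any $x\in\R^n$
in terms of $m$ other coordinates and a low rank projection of $Ax$, and which fails with probability at most $Ce^{-cm}$.
It uses a test projection, in the spirit of \cite{RV deloc, NV}. We build the projection by discarding
long columns and then large singular directions, a device used for a different purpose in \cite{FP}.
Combined with exchangeability, the inequality controls kernels of random matrices, as well as the rows of $A^{-1}$.

In the second part we follow the sampling scheme of \cite{TV smin}, which reduces $A$ to a small matrix $\Gamma$.
The bounds from the first part take the place of the moment assumptions, and we obtain Theorem~A with an additive error.

The third part shows that the probability in \eqref{RT bound} is almost linear in $\eps$ near zero, so that
its slope can be read off from the second part. Transferring information between scales in this way is the strategy of
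\cite{SSS}, and a linearity statement for signs appears in \cite{HC}. Both papers truncate a quadratic form
in the last row of $A$ by means of subgaussian concentration, which is unavailable here.
We keep the whole form, and replace it with a binomial variable whose success probability is a Gaussian
function of the row. The resulting Fourier estimates need only two moments.

\bigskip

Section~\ref{sec deloc} contains the proof of Theorem~B. Section~\ref{sec prelim} recalls what we need from \cite{RT}
and draws some consequences. The second and third parts of the argument occupy Sections~\ref{sec BE} and~\ref{sec slab},
and Section~\ref{sec final} completes the proof of Theorem~A.

Our notation is as follows. The letters $C,c$ stand for positive numbers which depend only on $\widetilde v,\widetilde u$ and may change from
line to line. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm,
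$P_E$ for the orthogonal projection onto $E$, and $\ii$ for the imaginary unit. Singular values are listed in non-increasing order.
By $X$ we denote a vector of independent copies of $\xi$, and by $\overline\xi$ the difference of two independent copies.
Let $A_k$ be the matrix formed by the first $n-k$ rows of $A$, and set
$$H_k:=\Bigl(\frac1n\sum_{j=1}^{n-k}s_j(A_k)^{-2}\Bigr)^{1/2}\in(0,\infty].$$
Subspaces and bases are always chosen measurably. Theorem~A is trivial for bounded $n$,
so from Section~\ref{sec prelim} on we assume that $n$ is large in terms of $\widetilde v,\widetilde u$.

\section{Delocalization of random kernels}\label{sec deloc}

Let $\phi$ be the characteristic function of $\xi$. For a vector $x$ of any dimension, define $\Psi(x)\ge0$ by
$$\Psi(x)^2:=\sum_j\bigl(1-|\phi(x_j)|^2\bigr)=\sum_j\E\bigl(1-\cos(x_j\overline\xi)\bigr)
=\frac12\sum_j\E\bigl|1-e^{\ii x_j\overline\xi}\bigr|^2 .$$
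This is a variant of a norm used in \cite{TV circ}. Since $z\le e^{-(1-z^2)/2}$ on $[0,1]$, we have
\begin{equation}\label{char}
\bigl|\E e^{\ii\langle x,X\rangle}\bigr|\le e^{-\Psi(x)^2/2}.
\end{equation}
The last expression for $\Psi$, Minkowski's inequality and the identity $\E\overline\xi^{\,2}=2$ give
\begin{equation}\label{subadd}
\Psi(x\pm y)\le\Psi(x)+\Psi(y),\qquad\Psi(x)\le\|x\|.
\end{equation}
In particular, $\Psi$ is $1$-Lipschitz. The next estimate is known (see, for example, \cite{FP}); we include a short proof.

\begin{lemma}\label{projection}
If $Q$ is a fixed orthogonal projection of rank at least $d$, then $\P\{\|QX\|^2\le cd\}\le Ce^{-cd}$.
\end{lemma}
\begin{proof}
Let $g$ be an independent standard Gaussian vector and put $f:=\Psi(Qg)$.
The $j$-th coordinate of $Qg$ has variance $Q_{jj}\le1$, so by concavity
$$\E f^2=\sum_j\E\bigl(1-e^{-Q_{jj}\overline\xi^{\,2}/2}\bigr)\ge d\;\E\bigl(1-e^{-\overline\xi^{\,2}/2}\bigr)\ge c_0d,$$
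where $c_0:=(1-\widetilde u)(1-e^{-\widetilde v^2/2})$. We may assume that $c_0d\ge2$.
As $f$ is a $1$-Lipschitz function of $g$, its variance is at most one, whence $(\E f)^2\ge c_0d/2$.
Gaussian concentration gives $\P\{f\le\E f/2\}\le e^{-(\E f)^2/8}$. Therefore, by \eqref{char},
$$\E e^{-\|QX\|^2/2}=\E e^{\ii\langle Qg,X\rangle}\le\E e^{-f^2/2}\le2e^{-c_0d/16}.$$
By Markov's inequality, $\P\{\|QX\|^2\le c_0d/16\}\le2e^{-c_0d/32}$.
\end{proof}

The main statement of the section is

\begin{prop}\label{one coordinate}
Let $k\ge0$ and $m$ be integers with $\max(1,2k)\le m\le n-1$. With probability at least $1-Ce^{-cm}$,
there is an orthogonal projection $Q$ of rank at most $m$ such that
$$x_1^2\le C\Bigl(\frac1m\|QA_kx\|^2+\sum_{j=2}^{m+1}x_j^2\Bigr)\qquad\mbox{for all }x\in\R^n.$$
\end{prop}
\begin{proof}
Let $Y_1,\dots,Y_n\in\R^{n-k}$ be the columns of $A_k$, and condition on those with $j>m+1$.
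Their orthogonal complement has dimension at least $m-k+1$, so it contains a subspace $W$ of dimension $\lceil m/2\rceil$.

Call $j\in\{2,\dots,m+1\}$ {\it long} if $\|P_WY_j\|^2>16m$, and {\it short} otherwise.
Since $\E\|P_WY_j\|^2\le m$, the indices are long independently, each with probability at most $1/16$.
By Hoeffding's inequality, with probability at least $1-e^{-m/128}$ there are at most $m/8$ long indices.
Fix $Y_2,\dots,Y_{m+1}$ for which this holds.

Let $Z$ be the matrix with columns $P_WY_j$, $j$ short. Then $\|Z\|_{\HS}^2\le16m^2$, so at most $m/8$
singular values of $Z$ exceed $\sqrt{128m}$. Let $Q$ be the projection onto the set of vectors in $W$ that are orthogonal
to the corresponding left singular vectors and to $P_WY_j$ for all long $j$.
The rank of $Q$ lies between $m/4$ and $m$. Further, $\|QZ\|\le\sqrt{128m}$, and $QY_j=0$ if $j$ is long or $j>m+1$.
Hence for all $x$,
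$$|x_1|\,\|QY_1\|\le\|QA_kx\|+\sqrt{128m}\,\Bigl(\sum_{j=2}^{m+1}x_j^2\Bigr)^{1/2}.$$
The projection $Q$ does not depend on $Y_1$. By Lemma~\ref{projection}, $\|QY_1\|^2\ge cm$ with probability at least $1-Ce^{-cm}$.
\end{proof}

Exchangeability converts such a comparison into a tail bound.

\begin{lemma}\label{exchange}
Let $w_1,\dots,w_n$ be non-negative exchangeable variables with $\sum_jw_j\le n$, and let $k,C_0\ge1$ and $c_0>0$. Assume that
$$\P\Bigl\{w_1>C_0\Bigl(1+\sum_{j=2}^{m+1}w_j\Bigr)\Bigr\}\le C_0e^{-c_0m}$$
for all integers $m\in[2k,n-1]$. Then $\P\{w_1>15C_0t\}\le2C_0e^{-c_0t}$ for all $t\ge k$.
\end{lemma}
\begin{proof}
Put $m:=\lceil2t\rceil\le3t$. If $m\ge n$, the event $\{w_1>5C_0m\}$ is empty. Otherwise, note that
$\E(w_j\,|\,w_1)\le n/(n-1)\le2$ for $j\ge2$. So, given $w_1$, we have $\sum_{j=2}^{m+1}w_j\le4m$ with probability at least $1/2$.
It follows that $\frac12\P\{w_1>5C_0m\}\le C_0e^{-c_0m}$.
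\end{proof}

\begin{prop}\label{moments}
\begin{enumerate}
\item[a)] Let $1\le k<n$, $E:=\ker A_k$ and $w_j:=n\|P_Ee_j\|^2/\dim E$.
Then $\P\{w_j>Ct\}\le Ce^{-ct}$ for all $t\ge k$. In particular, $\E w_j^2\le Ck^2$.
\item[b)] When $A$ is invertible, let $Y_1^*,\dots,Y_n^*$ be the rows of $A^{-1}$. Then
$$\E\,\frac{\|Y_j^*\|^4}{(1+H_0^2)^2}\,\one_{\{\det A\ne0\}}\le C.$$
\end{enumerate}
\end{prop}
\begin{proof}
a) The $w_j$ sum to $n$, and are exchangeable because the columns of $A_k$ are.
Summing the inequality of Proposition~\ref{one coordinate} over an orthonormal basis of $E$ gives
$w_1\le C\sum_{j=2}^{m+1}w_j$. Thus Lemma~\ref{exchange} applies.

b) Set $w_j:=\|Y_j^*\|^2/(1+H_0^2)$ if $A$ is invertible, and $w_j:=0$ otherwise.
These variables are exchangeable, and their sum is at most $n$ because $\sum_j\|Y_j^*\|^2=nH_0^2$.
Apply Proposition~\ref{one coordinate} with $k=0$ to $x=A^{-1}e_l$, and sum over $l$. Since $\|Q\|_{\HS}^2\le m$, we get
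$\|Y_1^*\|^2\le C(1+\sum_{j=2}^{m+1}\|Y_j^*\|^2)$. Now divide by $1+H_0^2$ and use Lemma~\ref{exchange} with $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
It suffices to consider $C\le t\le\sqrt n$. By \eqref{RT bound}, the kernel of $A_1$ is a line outside an event of probability
$Ce^{-cn}\le Ce^{-ct^2}$. A unit vector $x$ spanning this line satisfies $nx_j^2=w_j$.
Apply Proposition~\ref{moments}a) with $k=1$ and take the union bound over $j$.
\end{proof}

\section{The smallest singular value --- Preliminaries}\label{sec prelim}

We use two notions going back to Rudelson and Vershynin. Given $\theta\in(0,1)$, a unit vector in $\R^n$ is {\it compressible}
if it lies within distance $\theta$ of a vector with at most $\theta n$ non-zero coordinates; other unit vectors are {\it incompressible}.
For a unit vector $x$ and $h>0$, $r\in(0,1)$, put
$$\LCD_{h,r}(x):=\inf\bigl\{t>0:\,\dist(tx,\Z^n)<\min(rt,h)\bigr\}.$$
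Parts a) and c) of the next theorem are consequences of the covering theorem for random ellipsoids proved in \cite{RT}.

\begin{theor}[{\cite[Proposition~5.2, Lemmas~5.6 and~5.8]{RT}}]\label{RT input}
There are $\theta,r\in(0,1)$, $q,c>0$ and $L\ge1$, depending only on $\widetilde v,\widetilde u$, for which the following holds.
\begin{enumerate}
\item[a)] With probability at least $1-5e^{-cn}$, all compressible $y$ satisfy $\|Ay\|\ge c\sqrt n$.
\item[b)] Every incompressible $y$ has $\LCD_{h,r}(y)\ge q\sqrt n$ for all $h>0$.
\item[c)] Let $h\ge1$ and $k>0$, and let $S_k$ be the set of incompressible $y$ with $k\le\LCD_{h,r}(y)<2k$.
There is a non-random set $\Net_k\subset S_k$ with $|\Net_k|\le(kL/\sqrt n)^n$ such that, with probability at least $1-4e^{-n/32}$,
for every $y\in S_k$ there is $y'\in\Net_k$ with $\|A(y-y')\|\le hL\sqrt n/k$.
\end{enumerate}
\end{theor}

We need the random normal theorem \cite[Theorem~5.9]{RT} for $n-3$ rows in place of $n-1$.
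The argument is that of \cite{RV, RT}, and we give it in full.

\begin{prop}\label{kernel}
There is $\kappa\in(0,1]$, depending only on $\widetilde v,\widetilde u$, such that with probability at least $1-Ce^{-cn}$
the subspace $E=\ker A_3$ satisfies
\begin{equation}\label{unstructured}
\Psi(x)^2\ge\kappa\min(\|x\|^2,n)\quad\mbox{for all }x\in E\mbox{ with }\|x\|\le2M,
\end{equation}
where $M:=e^{\kappa n/20}$.
\end{prop}
\begin{proof}
Put $b:=2/\sqrt{1-\widetilde u}$. By \eqref{levy} and Chebyshev's inequality,
$\P\{\widetilde v\le|\overline\xi|\le b\}\ge(1-\widetilde u)/2$. Since $1-\cos(2\pi z)\ge8\dist(z,\Z)^2$, we have
$\Psi(x)^2\ge8\,\E\dist(\overline\xi x/2\pi,\Z^n)^2$. Consequently, for a unit vector $y$ with $\LCD_{h,r}(y)\ge k$,
\begin{equation}\label{lcd psi}
\Psi(\tau y)\ge c_1\min(|\tau|,h)\qquad\mbox{whenever }|\tau|\le k/b,
\end{equation}
where $c_1\in(0,1]$ does not depend on $h$ or $k$. Set $s:=c_1/(2e^3L^2)$ and $h:=s\sqrt n$.

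If $E$ contains a compressible vector $y$, then $\E(\|Ay\|^2\,|\,A_3)=3$, so $\|Ay\|^2\le6$ with conditional
probability at least $1/2$. By Theorem~\ref{RT input}a), $E$ contains a compressible vector with probability at most $10e^{-cn}$.

Next, let $q\sqrt n\le k\le e^{c_2n}$, and put $\sigma:=hL/k\ge e^{-c_2n}$. For $y\in S_k$ and a standard Gaussian variable $g$,
relations \eqref{char} and \eqref{lcd psi} give
$$\E e^{-\langle y,X\rangle^2/2\sigma^2}\le\E e^{-\Psi(gy/\sigma)^2/2}
\le\frac\sigma{c_1}+e^{-c_1^2h^2/2}+\P\Bigl\{|g|>\frac{hL}b\Bigr\}\le\frac{2\sigma}{c_1},$$
provided that $c_2\in(0,1/3]$ is small enough. By Markov's inequality and independence of the rows,
$\P\{\|A_3y\|\le\sigma\sqrt n\}\le e^{n/2}(2\sigma/c_1)^{n-3}$. The sum of these bounds over $y\in\Net_k$ is at most
$$e^{n/2}(2sL^2/c_1)^n(2\sigma/c_1)^{-3}\le e^{n/2-3n+3c_2n}\le e^{-n}.$$
As $\|A_3(y-y')\|\le\|A(y-y')\|$, Theorem~\ref{RT input}c) yields $\P\{E\cap S_k\ne\emptyset\}\le5e^{-n/32}$.

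Take the union bound over the at most $Cn$ values $k=2^jq\sqrt n\le e^{c_2n}$, $j\ge0$. In view of Theorem~\ref{RT input}b),
with probability at least $1-Ce^{-cn}$ all unit vectors in $E$ have $\LCD_{h,r}\ge e^{c_2n}$.
Then \eqref{lcd psi} gives \eqref{unstructured} with $\kappa:=\min(c_1^2s^2,c_2)$.
\end{proof}

The numbers $\kappa$ and $M$ are fixed from now on. We call a subspace {\it unstructured} if it satisfies \eqref{unstructured};
this property passes to smaller subspaces. We will use the Fej\'er kernel
$$\Lambda(z):=\Bigl(\frac{\sin(z/2)}{z/2}\Bigr)^2=\int_{-1}^1(1-|\tau|)e^{\ii\tau z}\,d\tau .$$
It satisfies $\one_{[-1,1]}\le2\Lambda$, and $\Lambda/2\pi$ is a probability density with characteristic function $(1-|\tau|)_+$.

\begin{lemma}\label{distance}
Let $k\in\{0,1,2\}$, and let $d_{k,i}$ be the distance from the $i$-th row of $A_k$ to the span of its other rows. Then
$\P\{d_{k,i}\le t\}\le Ct^{k+1}+Ce^{-cn}$ for all $t>0$.
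\end{lemma}
\begin{proof}
We may assume that $t\ge1/M$. Let $X$ be the $i$-th row, and condition on the other rows, of which there are at least $n-3$.
Their orthogonal complement contains orthonormal vectors $z_0,\dots,z_k$, and by Proposition~\ref{kernel} it is unstructured
with probability at least $1-Ce^{-cn}$. In that case the conditional probability of $\{d_{k,i}\le t\}$ is at most
$$8\,\E\prod_{l=0}^k\Lambda\bigl(\langle z_l,X\rangle/t\bigr)
\le8t^{k+1}\int_{[-M,M]^{k+1}}e^{-\kappa\min(\|\tau\|^2,n)/2}\,d\tau\le Ct^{k+1}.$$
Here we used \eqref{char} and the inequality $M^3e^{-\kappa n/2}\le1$.
\end{proof}

\begin{prop}\label{HS}
For $k\in\{0,1\}$ and $x\ge1$ we have $\P\{H_k>x\}\le Cx^{-k-1}+Ce^{-cn}$.
\end{prop}
\begin{proof}
The diagonal entries of $(A_2A_2^T)^{-1}$ are $d_{2,i}^{-2}$, so $H_2^2=\frac1n\sum_id_{2,i}^{-2}$
(both sides are infinite if the rows are dependent). By Lemma~\ref{distance}, there is $c'>0$ such that
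$\P\{d_{2,i}\le t\}\le Ct^3$ for all $t\ge e^{-c'n}$. Hence $\min_id_{2,i}>e^{-c'n}$ with probability at least $1-Ce^{-cn}$, and
$\E\,d_{2,i}^{-2}\one_{\{d_{2,i}>e^{-c'n}\}}\le C$. By Markov's inequality,
\begin{equation}\label{H2}
\P\{H_2>x\}\le Cx^{-2}+Ce^{-cn}.
\end{equation}

Now let $k\in\{0,1\}$ and $N:=n-k$. We claim that
\begin{equation}\label{smin rect}
\P\{s_N(A_k)\le t\,n^{-1/2}\}\le Ct^{k+1}+Ce^{-cn},\qquad t>0.
\end{equation}
This is the ``invertibility via distance'' argument of \cite{RV}. Suppose that $t\le1$ and $\|A_k^Ty\|\le tn^{-1/2}$ for a unit vector $y\in\R^N$.
Theorem~\ref{RT input}a), applied to an $N\times N$ submatrix of $A_k^T$, shows that outside an event of probability $Ce^{-cn}$
such a $y$ must be incompressible. It then has more than $\theta N$ coordinates with $|y_i|>\theta/\sqrt N$.
Since $\|A_k^Ty\|\ge|y_i|d_{k,i}$, more than $\theta N$ of the distances $d_{k,i}$ are at most $t/\theta$.
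This has probability at most $\theta^{-1}\P\{d_{k,1}\le t/\theta\}$, and \eqref{smin rect} follows from Lemma~\ref{distance}.

Finally, $s_j(A_k)\ge s_j(A_{k+1})$ for $j<N$, so $H_k^2\le H_{k+1}^2+(n\,s_N(A_k)^2)^{-1}$.
Combine this with \eqref{H2} and \eqref{smin rect}, first for $k=1$ and then for $k=0$.
\end{proof}

\section{Edelman's law under two moments}\label{sec BE}

For a non-negative random variable $Z$, set $\Delta(Z):=\sup_{t\ge0}|\P\{Z\le t\}-F(t)|$. In this section we prove

\begin{theor}\label{BE}
We have $\Delta(\sqrt n\,s_n(A))\le C\beta_n^{1/63}$.
\end{theor}

We record two elementary facts. First, since $\E\xi^2\one_{\{|\xi|\ge1/2\}}\ge3/4$,
\begin{equation}\label{beta lower}
\tfrac38\,n^{-1/2}\le\beta_n\le1.
\end{equation}
Second, both $F(t)$ and $F(t^{-1/2})$ are Lipschitz functions of $t>0$. Hence, if one of the events
$\{|Z-Z'|\le\eta\}$ and $\{|Z^{-2}-Z'^{-2}|\le\eta\}$ has probability at least $1-\eta'$, then
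\begin{equation}\label{stability}
|\Delta(Z)-\Delta(Z')|\le C\eta+\eta'.
\end{equation}

Let $Y_1,\dots,Y_n$ be the columns of $A$, and let $1\le m<n$. Choose an $n\times m$ matrix $U$, depending only on $Y_{m+1},\dots,Y_n$,
whose columns are orthonormal and orthogonal to these vectors. Following \cite{TV smin}, define the $m\times m$ matrix
$$\Gamma:=U^T[Y_1,\dots,Y_m].$$

\begin{lemma}[Sampling]\label{sampling}
We have $\bigl|\Delta(\sqrt n\,s_n(A))-\Delta(\sqrt m\,s_m(\Gamma))\bigr|\le Cm^{-1/7}$.
\end{lemma}
\begin{proof}
Suppose that $A$ is invertible. Regard the rows $Y_j^*$ of $A^{-1}$ as column vectors, and put
$\Sigma_l:=\frac1l\sum_{j\le l}Y_j^*(Y_j^*)^T$. Let $V$ be the matrix formed by the first $m$ rows of $A^{-1}$.
These rows are orthogonal to $Y_{m+1},\dots,Y_n$, so $V=VUU^T$. Thus $VU\Gamma=V[Y_1,\dots,Y_m]$ is the identity,
and $V=\Gamma^{-1}U^T$. Therefore
$$\|\Sigma_m\|=\bigl(\sqrt m\,s_m(\Gamma)\bigr)^{-2},\qquad\|\Sigma_n\|=\bigl(\sqrt n\,s_n(A)\bigr)^{-2}.$$

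For vectors $z_1,\dots,z_n$ with mean $\overline z$ in a Euclidean space, and a uniform random $m$-subset $I$ of the indices,
$$\E\Bigl\|\frac1m\sum_{j\in I}z_j-\overline z\Bigr\|^2=\frac{n-m}{mn(n-1)}\sum_{j=1}^n\|z_j-\overline z\|^2\le\frac1{mn}\sum_{j=1}^n\|z_j\|^2.$$
A permutation of the columns of $A$ permutes the $Y_j^*$ and preserves $\Sigma_n$, $H_0$ and the law of $A$.
So the last inequality and Proposition~\ref{moments}b) give
$$\E\,\frac{\|\Sigma_m-\Sigma_n\|_{\HS}^2}{(1+H_0^2)^2}\,\one_{\{\det A\ne0\}}\le\frac Cm .$$
Put $\eta:=m^{-1/7}$. By Proposition~\ref{HS}, $H_0\le1/\eta$ (in particular, $A$ is invertible) with probability at least $1-C\eta$.
By Markov's inequality,
$$\P\bigl\{H_0\le1/\eta\mbox{ and }\|\Sigma_m-\Sigma_n\|_{\HS}>\eta\bigr\}\le\frac C{m\eta^6}=C\eta .$$
It remains to apply \eqref{stability}.
\end{proof}

If $A$ is standard Gaussian, then so is $\Gamma$, and $\Delta(\sqrt n\,s_n(A))\to0$ by Edelman's theorem and the continuity of $F$.
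Letting $n\to\infty$ in Lemma~\ref{sampling}, we see that an $m\times m$ standard Gaussian matrix $G$ satisfies
\begin{equation}\label{gaussian rate}
\Delta(\sqrt m\,s_m(G))\le Cm^{-1/7}.
\end{equation}

\begin{lemma}[Gaussian replacement]\label{replacement}
We have $\Delta(\sqrt m\,s_m(\Gamma))\le Cm^{-1/7}+Cm^8\beta_n$.
\end{lemma}
\begin{proof}
Let $G,G'$ be $m\times m$ standard Gaussian matrices, independent of each other and of $A$, and let $\sigma:=m^{-4/3}$.
Fix $t\ge0$, and for an $m\times m$ matrix $Z$ define
$$f(Z):=\P\{\sqrt m\,s_m(Z+\sigma G')\le t\}.$$
This is the convolution of an indicator with a Gaussian density. Hence, for $l\le3$, its $l$-th derivative
in a direction $W$ is at most $C\sigma^{-l}\|W\|_{\HS}^l$ in absolute value.

Condition on $Y_{m+1},\dots,Y_n$. Let $u_1,\dots,u_n\in\R^m$ be the rows of $U$, and put $\omega_i:=n\|u_i\|^2$. Then
$$\Gamma=\sum_{i\le n,\,j\le m}a_{ij}\,u_ie_j^T.$$
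Replacing the $a_{ij}$ one at a time with independent standard Gaussian variables produces a matrix distributed as $G$.
The remainder in the second order Taylor expansion of $a\mapsto f(Z+a\,u_ie_j^T)$ at zero is at most
$$C\sigma^{-3}\min\bigl(a^2\|u_i\|^2,|a|^3\|u_i\|^3\bigr)\le C\sigma^{-3}\,\frac{1+\omega_i^{3/2}}n\;a^2\min\bigl(1,|a|/\sqrt n\bigr).$$
The expectation of $a^2\min(1,|a|/\sqrt n)$ equals $\beta_n$ for $a=\xi$, and is at most $6\beta_n$ for Gaussian $a$, by \eqref{beta lower}.
The first two moments agree at each step, so
$$\bigl|\E(f(\Gamma)\,|\,Y_{m+1},\dots,Y_n)-\E f(G)\bigr|\le C\sigma^{-3}m\beta_n\cdot\frac1n\sum_{i=1}^n\bigl(1+\omega_i^{3/2}\bigr).$$

Let $\Event$ be the event that $Y_{m+1},\dots,Y_n$ are linearly independent. By \eqref{RT bound} and \eqref{beta lower}, $\P(\Event^c)\le C\beta_n$.
On $\Event$, the matrix $UU^T$ is the projection onto the kernel of $[Y_{m+1},\dots,Y_n]^T$, and the latter matrix is distributed as $A_m$.
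Thus $\omega_i=mw_i$ in the notation of Proposition~\ref{moments}a) with $k=m$, and $\E\,\omega_i^{3/2}\one_{\Event}\le Cm^3$.
We obtain $|\E f(\Gamma)-\E f(G)|\le Cm^8\beta_n$ for every $t$, and so
$$\Delta\bigl(\sqrt m\,s_m(\Gamma+\sigma G')\bigr)\le\Delta\bigl(\sqrt m\,s_m(G+\sigma G')\bigr)+Cm^8\beta_n .$$
Since $\E\|G'\|\le2\sqrt m$, we have $\P\{\sigma\sqrt m\|G'\|>m^{-1/6}\}\le2m^{-1/6}$.
By \eqref{stability}, deleting $\sigma G'$ changes each side by at most $Cm^{-1/6}$. Now use \eqref{gaussian rate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{BE}]
Apply the two lemmas with $m:=\lceil\beta_n^{-1/9}\rceil$, which is less than $n$ by \eqref{beta lower}.
\end{proof}

\section{Slabs of random width}\label{sec slab}

Throughout this section, we fix a unit vector $v\in\R^n$ spanning an unstructured line, a number $a\ge0$, and
a matrix $T$ with $n$ columns such that $a^2+\|T\|_{\HS}^2=1$. Define
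$$S:=\langle v,X\rangle,\qquad R:=\bigl(a^2+\|TX\|^2\bigr)^{1/2},\qquad\Theta(t):=\P\{|S|\le tR\}.$$
The variable $S$ may be discrete, and $R$ depends on the same vector $X$. Nevertheless, $\Theta$ is almost linear near zero.

\begin{prop}\label{slab}
Let $t_0:=M^{-1/4}$ and $\rho:=\Theta(t_0)/t_0$. Then $\rho\le C$, and
$$|\Theta(t)-\rho t|\le Ct\,(t+1/n)^{1/25}+Ct_0\qquad\mbox{for all }t\ge0.$$
The constant $C$ does not depend on $v$, $a$ or $T$.
\end{prop}

We need two lemmas. The first limits the contribution of large values of $R$.

\begin{lemma}\label{weighted}
For $t\ge1/M$ and $K\ge1$ we have
$$\P\{|S|\le t\}\le Ct\qquad\mbox{and}\qquad\P\{|S|\le tR,\ R>K\}\le Ct/K.$$
In particular, $\Theta(t)\le Ct$.
\end{lemma}
\begin{proof}
For $w\in\R^n$, expand $\E\langle w,X\rangle^2e^{\ii\tau S}=\sum_{j,l}w_jw_l\,\E X_jX_le^{\ii\tau S}$, and factor each expectation over the coordinates.
As in \eqref{char}, the coordinates other than $j,l$ contribute at most $e^{1-\Psi(\tau v)^2/2}$ in absolute value. For the remaining ones, use
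$$|\E\xi^2e^{\ii z\xi}|\le1,\qquad|\E\xi e^{\ii z\xi}|=|\E\xi(e^{\ii z\xi}-1)|\le|z|.$$
Since $\sum_j|w_jv_j|\le\|w\|$, this gives
$|\E\langle w,X\rangle^2e^{\ii\tau S}|\le\|w\|^2(1+\tau^2)e^{1-\Psi(\tau v)^2/2}$.
Summing over the rows $w$ of $T$, we get
\begin{align*}
\E(1+R^2)\one_{\{|S|\le t\}}&\le2\,\E(1+R^2)\Lambda(S/t)\le2t\int_{-M}^M\bigl|\E(1+R^2)e^{\ii\tau S}\bigr|\,d\tau\\
&\le Ct\int_{-M}^M(1+\tau^2)e^{-\kappa\min(\tau^2,n)/2}\,d\tau\le Ct .
\end{align*}
This proves the first bound. For the second, split according to $2^jK<R\le2^{j+1}K$:
$$\P\{|S|\le tR,\ R>K\}\le\sum_{j\ge0}(2^jK)^{-2}\,\E R^2\one_{\{|S|\le2^{j+1}Kt\}}\le Ct/K.\qedhere$$
\end{proof}

The second lemma says that a Gaussian weight in $R$ creates no high frequencies in the law of $S$.

\begin{lemma}\label{frequencies}
Let $\ell\ge1$, $0\le\lambda\le\ell$ and $0<\tau_0\le\sqrt n$. Then
$$\int_{\tau_0\le|\tau|\le M}\bigl|\E e^{-\lambda R^2/2}e^{\ii\tau S}\bigr|\,d\tau\le C\exp(-c\tau_0^2/\ell).$$
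\end{lemma}
\begin{proof}
Let $g$ be an independent standard Gaussian vector and put $w:=\sqrt\lambda\,T^Tg$.
Then $e^{-\lambda\|TX\|^2/2}=\E_ge^{\ii\langle w,X\rangle}$. By \eqref{char}, the integral is at most $\E J(w)$, where
$$J(w):=\int_{\tau_0\le|\tau|\le M}e^{-\Psi(\tau v+w)^2/2}\,d\tau .$$
For any $w$, let $\tau_*$ minimize $\Psi(\tau v+w)$ over $[-M,M]$. By \eqref{subadd},
$\Psi((\tau-\tau_*)v)\le2\Psi(\tau v+w)$ on this interval. Hence \eqref{unstructured} yields
$$J(w)\le\int_{-2M}^{2M}e^{-\kappa\min(\tau^2,n)/8}\,d\tau\le C.$$
If $\|w\|^2\le\kappa\tau_0^2/4$, then \eqref{subadd} and \eqref{unstructured} give $\Psi(\tau v+w)\ge\Psi(\tau v)/2$ for $\tau_0\le|\tau|\le M$, so
$$J(w)\le\int_{|\tau|\ge\tau_0}e^{-\kappa\tau^2/8}\,d\tau+2Me^{-\kappa n/8}\le Ce^{-\kappa\tau_0^2/16}.$$
Finally, $\E e^{\|T^Tg\|^2/4}=\prod_j(1-s_j(T)^2/2)^{-1/2}\le\sqrt2$, because $\|T\|_{\HS}\le1$. Thus
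$\P\{\|w\|^2>\kappa\tau_0^2/4\}\le\sqrt2\exp(-\kappa\tau_0^2/(16\ell))$. The three estimates together give the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{slab}]
We first show that for every integer $K\in[2,n^{1/25}]$ there is a number $\rho_K$ such that
\begin{equation}\label{fixed K}
|\Theta(t)-\rho_Kt|\le Ct/K\qquad\mbox{for all }t\in[t_0,K^{-25}].
\end{equation}

{\it Step 1: modification of $R$ and $S$.} Put $\ell:=K^{10}$ and $y:=\exp(-R^2/(2K^2))$.
As in Bernstein's proof of the Weierstrass theorem, let $N$ be binomial with parameters $\ell$ and $y$, conditionally on $X$.
For $z\in[0,1]$, set $\psi(z):=K\min(1,\sqrt{2\ln(1/z)})$, so that $\psi(y)=\min(R,K)$.
Let $\zeta$ have density $\Lambda/2\pi$ and be independent of $(X,N)$. Define
$$\widetilde R:=\psi(N/\ell)\in[0,K],\qquad\widetilde S:=S+\zeta/M.$$

The function $\psi^2$ is $4K^2$-Lipschitz, so $|\psi(z)-\psi(z')|\le2K|z-z'|^{1/2}$. By Chebyshev's inequality,
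$$\P\bigl\{|\widetilde R-\min(R,K)|>1/K\;\big|\;X\bigr\}\le\P\bigl\{|N/\ell-y|>1/(4K^4)\;\big|\;X\bigr\}\le4K^{-2}.$$
Let $t\in[t_0,K^{-25}]$. By Lemma~\ref{weighted}, each of the events
$$\{|S|\le Kt,\ |\widetilde R-\min(R,K)|>1/K\},\qquad\{|S|\le tR,\ R>K\}$$
has probability at most $Ct/K$. The same is true of $\{|\widetilde S-S|>t/K\}$, because $\P\{|\zeta|>x\}\le2/x$ and $K^2\le1/t\le Mt^2$.
Outside these three events,
$$|\widetilde S|\le t(\widetilde R-2/K)\quad\Longrightarrow\quad|S|\le tR\quad\Longrightarrow\quad|\widetilde S|\le t(\widetilde R+2/K).$$
Writing $\Theta_\pm(t):=\P\{|\widetilde S|\le t(\widetilde R\pm2/K)\}$, we obtain
\begin{equation}\label{sandwich}
\Theta_-(t)-Ct/K\le\Theta(t)\le\Theta_+(t)+Ct/K.
\end{equation}

{\it Step 2: the joint law of $\widetilde S$ and $N$.} For $0\le j\le\ell$, put
$$\varphi_j(\tau):=\E\,\one_{\{N=j\}}e^{\ii\tau S}=\binom\ell j\E\,y^j(1-y)^{\ell-j}e^{\ii\tau S}.$$
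By Fourier inversion, the measure $\P\{\widetilde S\in\cdot\,,\ N=j\}$ has the continuous density
$$p_j(x)=\frac1{2\pi}\int_{-M}^M(1-|\tau|/M)\,\varphi_j(\tau)e^{-\ii\tau x}\,d\tau .$$
Since $\sum_j\varphi_j(\tau)=\E e^{\ii\tau S}$, relations \eqref{char} and \eqref{unstructured} give $\sum_jp_j(0)\le C$.

Expand the polynomials $\binom\ell jy^j(1-y)^{\ell-j}$ in powers of $y$. The absolute values of all their coefficients add up to
$\sum_j\binom\ell j2^{\ell-j}=3^\ell$, and each power has the form $e^{-\lambda R^2/2}$ with $0\le\lambda\le\ell$.
Lemma~\ref{frequencies} with $\tau_0:=K^{11}\le\sqrt n$ therefore gives
$$\sum_j\int_{\tau_0\le|\tau|\le M}|\varphi_j(\tau)|\,d\tau\le C\,3^{K^{10}}\exp(-cK^{12})\le CK^{-2}.$$
For $|\tau|\le\tau_0$ we use $\sum_j|\varphi_j(\tau)|\le1$ and $|e^{-\ii\tau x}-1|\le|\tau x|$. As $t\le K^{-25}$, we arrive at
\begin{equation}\label{flat}
\sum_j|p_j(x)-p_j(0)|\le|x|K^{22}+CK^{-2}\le CK^{-2}\qquad\mbox{for }|x|\le2Kt.
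\end{equation}

{\it Step 3: conclusion.} Put $\rho_K:=2\sum_j\psi(j/\ell)\,p_j(0)$, which does not depend on $t$. We have
$$\Theta_\pm(t)=\sum_j\int_{|x|\le t(\psi(j/\ell)\pm2/K)}p_j(x)\,dx,$$
and all the domains of integration lie in $[-2Kt,2Kt]$. By \eqref{flat},
$$|\Theta_\pm(t)-\rho_Kt|\le4Kt\cdot CK^{-2}+\frac{4t}K\sum_jp_j(0)\le\frac{Ct}K .$$
Together with \eqref{sandwich}, this proves \eqref{fixed K}.

By Lemma~\ref{weighted}, $\rho\le C$ and $\Theta(t)\le C\max(t,t_0)$. This gives the proposition when $t\le t_0$ or $t+1/n>2^{-25}$.
Otherwise, take $K:=\lfloor(t+1/n)^{-1/25}\rfloor$. Applying \eqref{fixed K} at $t_0$, we get $|\rho-\rho_K|\le C/K$;
applying it at $t$ then finishes the proof.
\end{proof}

\section{The smallest singular value --- proof of Theorem~A}\label{sec final}

Write $F_n(\eps):=\P\{s_n(A)\le\eps n^{-1/2}\}$.

\begin{prop}\label{linear}
There is a number $\alpha_n\ge0$, depending only on $n$ and the law of $\xi$, such that
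$$|F_n(\eps)-\alpha_n\eps|\le C\eps\,(\eps+1/n)^{1/25}+Ce^{-cn}\qquad\mbox{for all }\eps\ge0.$$
\end{prop}
\begin{proof}
By right continuity, we may assume that $\eps>0$. Let $D:=(1/n+H_1^2)^{1/2}$. By Proposition~\ref{HS}, there is $c'>0$ such that
$\P\{D>x\}\le Cx^{-2}$ for $1\le x\le e^{c'n}$. Let $\Event$ be the event that $D\le e^{c'n}$ and $\ker A_1$ is unstructured.
Since $\ker A_1\subset\ker A_3$, Proposition~\ref{kernel} and the tail bound for $D$ give
\begin{equation}\label{good event}
\P(\Event^c)\le Ce^{-cn},\qquad\E\,D^{3/2}\one_{\Event}\le C.
\end{equation}

Condition on a realization of $A_1$ in $\Event$. Let $s_1,\dots,s_{n-1}>0$ be its singular values,
$v_1,\dots,v_{n-1}$ its right singular vectors, and $v$ a unit vector in its kernel. Let $X$ be the last row of $A$, and set
$$S:=\langle v,X\rangle,\qquad R^2:=\frac1{nD^2}\Bigl(1+\sum_{j<n}\frac{\langle v_j,X\rangle^2}{s_j^2}\Bigr).$$
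By the choice of $D$, this pair is of the form considered in Section~\ref{sec slab}.
Let $\Theta$ and $\rho=\rho(A_1)$ be the corresponding function and number.

Put $\lambda:=\eps n^{-1/2}$ and $t:=\eps D$, and assume first that $t\le1/2$. For every $j$ we have $\lambda/s_j\le\eps H_1\le t$.
As in \cite{SSS}, we use the rank one update formula for $A^TA=A_1^TA_1+XX^T$:
$$\det(A^TA-\lambda^2I)=\prod_{j<n}(s_j^2-\lambda^2)\cdot\Bigl[S^2-\lambda^2\Bigl(1+\sum_{j<n}\frac{\langle v_j,X\rangle^2}{s_j^2-\lambda^2}\Bigr)\Bigr].$$
Since $s_{n-1}(A)\ge s_{n-1}>\lambda$, we have $s_n(A)\le\lambda$ exactly when the square bracket is non-positive.
The quantity subtracted from $S^2$ lies between $t^2R^2$ and $t^2R^2/(1-t^2)\le(t+t^2)^2R^2$. Hence
$$\Theta(t)\le\P\{s_n(A)\le\lambda\,|\,A_1\}\le\Theta(t+t^2),$$
and Proposition~\ref{slab} gives
$$\bigl|\P\{s_n(A)\le\lambda\,|\,A_1\}-\rho t\bigr|\le Ct\,(t+1/n)^{1/25}+Ct_0 .$$
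This inequality also holds for $t>1/2$, because $\rho\le C$. Its right-hand side is at most
$C\eps(\eps+1/n)^{1/25}(1+D)^{26/25}+Ce^{-cn}$. Integrating over $\Event$ and using \eqref{good event},
we obtain the statement with $\alpha_n:=\E\,\rho D\one_{\Event}$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
We use the elementary bounds $\eps-\eps^2/2\le F(\eps)\le\eps$. Put $\eps_0:=\beta_n^{1/126}$; by \eqref{beta lower}, $1/n\le\eps_0\le1$.
Theorem~\ref{BE} states that
\begin{equation}\label{additive}
|F_n(\eps)-F(\eps)|\le C\eps_0^2\qquad\mbox{for all }\eps\ge0.
\end{equation}
If $\eps\ge\eps_0$, then $F(\eps)\ge\eps_0/2$, so the right-hand side is at most $C\eps_0F(\eps)$.

To treat smaller $\eps$, compare \eqref{additive} with Proposition~\ref{linear} at the point $\eps_0$:
$$|\alpha_n-1|\,\eps_0\le C\eps_0^2+C\eps_0^{26/25}+Ce^{-cn}\le C\eps_0^{26/25}.$$
For $\eps\le\eps_0$, a second application of Proposition~\ref{linear} now gives
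$$|F_n(\eps)-F(\eps)|\le|F_n(\eps)-\alpha_n\eps|+|\alpha_n-1|\,\eps+\eps^2/2\le C\eps_0^{1/25}\eps+Ce^{-cn}.$$
In this range $\eps\le2F(\eps)$. Since $\eps_0\le\eps_0^{1/25}=\beta_n^{1/3150}$, the theorem is proved.
\end{proof}

\begin{rem}\label{necessity}
In Theorem~A, the factor $\beta_n^{\,\gamma}$ cannot be replaced with a vanishing sequence depending only on $\widetilde v,\widetilde u$,
and $\gamma$ cannot exceed one. To see this, fix $b\in(0,1/2]$ and let $\xi:=\sqrt{1-b}\,g+\sqrt b\,n^2z$, where $g$ is standard Gaussian and
$z\in\{-1,0,1\}$ is an independent symmetric variable with $\P\{z\ne0\}=n^{-4}$.
Then \eqref{levy} holds with absolute $\widetilde v,\widetilde u$, and $\beta_n\to b$.
With probability at least $1-n^{-2}$, the matrix $A$ coincides with $\sqrt{1-b}$ times a standard Gaussian matrix.
Hence $F_n(1)\to F((1-b)^{-1/2})\ge F(1)+cb$.
\end{rem}

\begin{thebibliography}{99}

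\bibitem{CL} Z. Che, P. Lopatto, Universality of the least singular value for sparse random matrices, arXiv:1711.00580.

\bibitem{Edelman} A. Edelman, Eigenvalues and condition numbers of random matrices, SIAM J. Matrix Anal. Appl. 9 (1988), 543--560.

\bibitem{FP} M. Fernandez V, A. R. Polavarapu, Intermediate singular values of random matrices under second-moment
and anti-concentration assumptions, arXiv:2608.30722.

\bibitem{Gong} S. Gong, The Spielman--Teng bound with the optimal exponential rate, arXiv:2612.05941.

\bibitem{Haggblom} C. E. H\"aggblom, Ultra-hard-edge universality under deterministic preconditioning, arXiv:2610.31143.

\bibitem{HC} H. He, G. Cheng, The smallest singular value of a random sign matrix: the Spielman--Teng conjecture, arXiv:2611.32090.

\bibitem{Livshyts} G. V. Livshyts, The smallest singular value of heavy-tailed not necessarily i.i.d.\ random matrices via random rounding,
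J. Anal. Math. 145 (2021), 257--306.

\bibitem{LTV} G. V. Livshyts, K. Tikhomirov, R. Vershynin, The smallest singular value of inhomogeneous square random matrices,
Ann. Probab. 49 (2021), 1286--1309.

\bibitem{Louvaris} M. Louvaris, Universality of the least singular value and singular vector delocalisation for L\'evy non-symmetric random matrices,
arXiv:2204.06399.

\bibitem{NV} H. H. Nguyen, V. H. Vu, Normal vector of a random hyperplane, Int. Math. Res. Not. (2018), 1754--1778.

\bibitem{RT} E. Rebrova, K. Tikhomirov, Coverings of random ellipsoids, and invertibility of matrices with i.i.d.\ heavy-tailed entries,
Israel J. Math. 227 (2018), 507--544. Statements are numbered as in the arXiv version.

\bibitem{RV} M. Rudelson, R. Vershynin, The Littlewood--Offord problem and invertibility of random matrices, Adv. Math. 218 (2008), 600--633.

\bibitem{RV deloc} M. Rudelson, R. Vershynin, Delocalization of eigenvectors of random matrices with independent entries,
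Duke Math. J. 164 (2015), 2507--2538.

\bibitem{SSS} A. Sah, J. Sahasrabudhe, M. Sawhney, On the Spielman--Teng conjecture, arXiv:2405.20308.

\bibitem{ST} D. A. Spielman, S.-H. Teng, Smoothed analysis of algorithms, Proceedings of the International Congress of Mathematicians,
Vol.~I (Beijing, 2002), 597--606.

\bibitem{TV circ} T. Tao, V. Vu, Random matrices: the circular law, Commun. Contemp. Math. 10 (2008), 261--307.

\bibitem{TV smin} T. Tao, V. Vu, Random matrices: the distribution of the smallest singular values, Geom. Funct. Anal. 20 (2010), 260--297.

\bibitem{Tatarko} K. Tatarko, An upper bound on the smallest singular value of a square random matrix, J. Complexity 48 (2018), 119--128.

\end{thebibliography}
\end{document}
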